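# Stretched exponential loss of memory for the 2-dimensional Allen–Cahn equation in a pure phase

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the renormalised Allen–Cahn equation on the whole plane, driven by a space-time white noise of small but fixed strength, so that there are two pure phases. We determine how fast solutions in the plus phase forget their initial condition. The autocorrelation of the stationary solution, and its mean distance from the solution started at $+\infty$, both decay like $\exp(-t^{1/2+o(1)})$. This is the law predicted by Huse and Fisher. The main tool is a coupling which shows that an external field of size $h$ can drag a solution through space at speed $h$, up to logarithms.

As an application we prove the Lifshitz law: the time needed to forget an arbitrary perturbation supported in a ball of radius $R$ is $R^{2+o(1)}$.

## 1 Introduction

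The subject of this article is the long time behaviour of the stochastic Allen–Cahn equation
$$(\partial_t-\Delta)X=-{:}X^3{:}+X+\sqrt{2\varepsilon}\,\xi \tag{1.1}$$
on $\mathbb R^2$. Here $\xi$ is a space-time white noise and ${:}X^3{:}$ is the Wick renormalised cube.

On a bounded domain and for small $\varepsilon$, two solutions which start near the same minimiser $\pm1$ and are driven by the same noise approach each other exponentially fast, with high probability. This was proved by Martinelli, Olivieri and Scoppola [MOS89] in one dimension and by Tsatsoulis and Weber [TW20] on a small 2-dimensional torus. Gess and Tsatsoulis [GT20] obtained synchronisation of arbitrary initial conditions on tori. In all these results the domain is fixed.

If one fixes a small $\varepsilon$ and passes to the plane, metastability turns into a phase transition [GJS75], and (1.1) has an invariant measure near each minimiser. The existing results on ergodicity and synchronisation in infinite volume, such as [BDW25, DHYZ25, DG26], concern regimes with a single phase. We are not aware of any rate of convergence in the presence of two phases.

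There is a well-known prediction. In the plus phase, a minus droplet of radius $R$ has probability $e^{-cR}$. Its boundary should move by curvature, so that it lives for a time $R^2$. This is the Lifshitz law [Li62]. Huse and Fisher [HF87] deduced that memory is carried by droplets of radius $\sqrt t$ and decays like $e^{-c\sqrt t}$.

These predictions have mostly been studied for the Glauber dynamics of the planar Ising model. There the lower bound $e^{-C\sqrt t}$ is known [BM02, MT10], and so is motion by curvature at zero temperature [LST14]. The difficulty lies in the upper bounds at a fixed positive temperature. The best ones known to us are $R^{C\log R}$ for the lifetime and $\exp(-e^{c\sqrt{\log t}})$ for the autocorrelation [LMST13].

In this article we prove both predictions for (1.1), with matching upper and lower bounds up to logarithmic factors.

We never describe the motion of an interface. Instead we use that (1.1) is invariant under *continuous* translations. A solution which is moved at speed $\beta$ solves the equation with an additional drift of size $\beta$, and by the comparison principle this drift can be paid for by an external field of size about $\beta$. Suppose that a droplet of radius $R$ survives for much longer than $R^2$. Then a field of size $\delta/R$ can carry it to either of two distant places, and by positive association it can produce droplets at both. But such a field changes equilibrium probabilities only by a factor $e^{C\delta R}$, while the second droplet costs $e^{-cR}$. This argument takes the form of an $L^1\to L^2$ bound for monotone observables, which we iterate.

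The coupling behind this bound appears to be new. The other ideas have precedents. Recursions for the distance between extremal solutions go back to [AH87, MO94]. The local bounds of Section 5 are of the type proved in [MoW20]. The lower bounds use a slow observable, in the spirit of [BM02]. The equilibrium input is the work of Glimm, Jaffe and Spencer [GJS75, GJS76].

### 1.1 Outline

Section 2 collects facts about the equation and the plus phase. In Section 3 we state our results and the four propositions behind the main upper bound. That bound is deduced from them in Section 4, and they are proved in Sections 5 and 6. In Section 7 we prove the Lifshitz law and the lower bounds. The Appendix contains a Peierls estimate.

### 1.2 Notation

We write $B(y,r)$ for a closed ball, $B_r=B(0,r)$, and $Q_r(z)=(t-r^2,t]\times B(y,r)$ for $z=(t,y)$. The Hölder–Besov spaces are denoted by $\mathcal C^\sigma$, and $\alpha=1/10$. The $\mathcal C^\sigma$ norm on a cylinder is the supremum in time of the spatial norm.

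We set $\tau_x\varphi=\varphi(\cdot-x)$, and $\psi^x(\varphi)=\psi(\tau_{-x}\varphi)$ for an observable $\psi$. We fix a smooth $\chi\ge0$ of integral one, supported in $(-\frac12,\frac12)^2$ and even in each coordinate, and put $F(\varphi)=\varphi(\chi)$. Distributions are ordered by $\varphi\le\varphi'$ if $\varphi'-\varphi$ is non-negative.

The constants $c,C>0$ may change from line to line and, except in the Appendix, may depend on $\varepsilon$.

## 2 Preliminaries

### 2.1 Solutions

A *field* is a function $g(t,y)$ which is piecewise constant in $t$ and bounded by a power of $\log(2+|y|)$. We need the equation with a field,
$$(\partial_t-\Delta)X=-{:}X^3{:}+X+g+\sqrt{2\varepsilon}\,\xi .\tag{2.1}$$
Let $Z_s$ solve $(\partial_t-\Delta+1)Z_s=\sqrt{2\varepsilon}\,\xi$ with $Z_s(s)=0$. Its Wick powers $Z_s^{(2)},Z_s^{(3)}$ are defined by spatial mollification. The renormalisation constant is the variance of the mollified Gaussian field with covariance $\varepsilon(1-\Delta)^{-1}$.

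Following [DPD03], we call $X$ a solution in a region of $(s,\infty)\times\mathbb R^2$ if $v=X-Z_s$ is continuous, locally bounded in $\mathcal C^{1/2}$, and satisfies there
$$(\partial_t-\Delta)v=-v^3+A_2v^2+A_1v+A_0+g,\tag{2.2}$$
where $A_2=-3Z_s$, $A_1=1-3Z_s^{(2)}$ and $A_0=2Z_s-Z_s^{(3)}$. This notion does not depend on $s$. The difference of two solutions with the same noise is a continuous function. Unless stated otherwise, solutions are driven by $\xi$ and have zero field.

We use three standard facts.

1. By [MW17], for every $\varphi$ in a polynomially weighted Besov space $\mathcal X$ of slightly negative regularity there is a unique global solution $X(t;\varphi)$, and it is continuous in $\varphi$. A field can be absorbed in $A_0$. For time-independent $g$ we write $P_t^g$ for the Markov semigroup, and $P_t=P_t^0$.
2. The solution is increasing in $\varphi$ and in $g$. This follows by approximation from Lemma 5.2 below; see also [GT20]. Adding a compactly supported field $k$ is the same as shifting $\xi$ by $k/\sqrt{2\varepsilon}$.
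3. In particular the solution is an increasing function of the noise. Apply the Harris inequality to the integrals of $\xi$ over finitely many cells and use martingale convergence. This gives, for bounded decreasing $\Phi,\Phi'$,
$$P_t^g\Phi\cdot P_t^g\Phi'\le P_t^g(\Phi\Phi').\tag{2.3}$$

We measure the size of the noise by
$$\mathcal N_s(y)=\sup_{t\in[s+1/4,\,s+1]}\sum_j\|A_j(t)\|_{\mathcal C^{-\alpha}(B(y,1))}.$$
By the usual Wiener chaos estimates [MW17, TW20], the supremum of $\mathcal N_s$ over a unit square exceeds $K$ with probability at most $Ce^{-cK^{2/3}}$. For large $M$ let
$$\ell_M(y)=\log(M+|y|),\qquad \mathcal G_s(M)=\{\mathcal N_s(y)\le\ell_M(y)^2\text{ for all }y\in\mathbb R^2\}.$$
A union bound gives
$$\mathbb P(\mathcal G_s(M)^c)\le C_kM^{-k}\quad\text{for every }k.\tag{2.4}$$

Lemma 5.1 bounds solutions at positive times independently of their initial condition. Hence, as $n\to\infty$, the solutions started from the constant $n$ increase to a solution $\bar X$ on $(0,\infty)$. By approximation, $X(t;\varphi)\le\bar X(t)$ for all $\varphi\in\mathcal X$. We call $\bar X$ the maximal solution, and $\bar X_s$ denotes the one started at time $s$. The function
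$$u(t)=\mathbb EF(\bar X(t))=\sup_\varphi P_tF(\varphi)$$
is finite and non-increasing. By the symmetry $X\mapsto-X$ we have $|P_tF|\le u(1)$ for $t\ge1$.

### 2.2 The plus phase

Let $\mu_{L,h}$ be the $\Phi^4_2$ measure on the torus of side $L$ associated with (2.1) and a constant field $h>0$. The plus phase is
$$\nu=\lim_{h\downarrow0}\lim_{L\to\infty}\mu_{L,h}.$$
For $h>0$ the infinite volume limit does not depend on the boundary conditions, by the Lee–Yang theorem [SG73] and [FS77]. After a rescaling and a change of Wick ordering, $\nu$ is the pure phase studied in [GJS76], with quartic coupling of order $\varepsilon$.

Let $\nu^-$ be the image of $\nu$ under $\varphi\mapsto-\varphi$. For bounded $g$ with compact support let $\nu_g\propto e^{\varphi(g)/\varepsilon}\nu$. We write $\preceq$ for stochastic domination and $\|\cdot\|_q$ for the norm of $L^q(\nu)$.

A *block* is a $2\times2$ array of sites of $\mathbb Z^2$. It is *good* for $\varphi$ if the four numbers $F^z(\varphi)$, with $z$ in the block, are all $\ge\frac12$ or all $\le-\frac12$. Otherwise it is *bad*.

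**Proposition 2.1.** *There is $\varepsilon_0>0$ such that the following hold for $\varepsilon\le\varepsilon_0$.*

1. *The measure $\nu$ is translation invariant, and $\nu_g$ is reversible for $P^g_t$.*
2. *The measures $\nu_g$ satisfy the FKG inequality and increase with $g$. Moreover $\nu^-\preceq\nu$.*
3. *For $f,f',g\ge0$ we have $0\le\operatorname{Cov}_{\nu_g}(\varphi(f),\varphi(f'))\le\operatorname{Cov}_\nu(\varphi(f),\varphi(f'))$.*
4. *There is $\gamma>0$ such that $\operatorname{Cov}_\nu(\varphi(f),\varphi(f'))\le Ce^{-\gamma|z-z'|}$ whenever $f,f'$ are bounded by one and supported in the unit squares centred at $z,z'$.*
5. *For every finite set $S$ of blocks, $\nu(\text{all blocks of }S\text{ are bad})\le e^{-10|S|}$.*

These are known results. Reversibility on tori [DPD03, RZZ17] passes to the limit, because the solutions are tight by Lemma 5.1 and the limit is identified by uniqueness. Item 2 is from [GRS75], item 3 is the GHS inequality [SG73], and item 4 is the mass gap of [GJS76]. Item 5 is a form of the Peierls estimate of [GJS75], and we recall a proof in the Appendix.

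From now on $\varepsilon\le\varepsilon_0$ is fixed. Let $X^+$ be the stationary solution on $\mathbb R\times\mathbb R^2$ with law $\nu$ at each time, and set
$$\rho(t,x)=\operatorname{Cov}\big(F(X^+(0)),F^x(X^+(t))\big)=\operatorname{Cov}_\nu(P_{t/2}F,P_{t/2}F^x).$$

**Lemma 2.2.**

(a) *Let $g\ge0$ have compact support, and let $g_z$ be its supremum on the unit square at $z\in\mathbb Z^2$. For $q<\infty$,*
$$\log\|d\nu_{-g}/d\nu\|_q\le C_q\sum_z(g_z+g_z^2).$$

(b) *Let $0\le k(t,y)\le g(y)$ be deterministic fields. Let $X^k$ coincide with $X^+$ up to some fixed time, and have field $k$ afterwards. Then for all $t$ and $z$,*
$$0\le\mathbb EF^z(X^k(t))-\nu(F)\le C\int g(y)e^{-\gamma|y-z|}\,dy .$$

(c) *We have $\rho(t,x)\le\rho(t,0)$ and $\rho(t,x)\le Ce^{-\gamma|x|}$.*

*Proof.* (a) By items 3 and 4, the second derivative of $\lambda\mapsto\log\nu(e^{\lambda\varphi(g)/\varepsilon})$ is at most $C\sum g_z^2$ for $\lambda\ge0$. Its first derivative at zero is at most $C\sum g_z$. Since $\nu^-\preceq\nu$, we have $\nu(e^{-q\varphi(g)/\varepsilon})\le\nu(e^{q\varphi(g)/\varepsilon})$. Finally, Jensen's inequality bounds the normalisation of $\nu_{-g}$ from below by $\exp(-C\sum g_z)$.

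(b) By monotone convergence we may assume that $g$ has compact support. Comparison, $\nu\preceq\nu_g$ and the invariance of $\nu_g$ give $\mathbb EF^z(X^k(t))\le\nu_g(F^z)$. Moreover
$$\nu_g(F^z)-\nu(F^z)=\varepsilon^{-1}\int_0^1\operatorname{Cov}_{\nu_{\lambda g}}(F^z,\varphi(g))\,d\lambda,$$
and we apply items 3 and 4.

(c) The first bound is the Cauchy–Schwarz inequality. For $g=\lambda\chi$ with $\lambda\ge0$ we have $\nu_g(P_tF^x)\le\nu_g(P_t^gF^x)=\nu_g(F^x)$, with equality at $\lambda=0$. Differentiating at $\lambda=0$ gives $\rho(t,x)\le\rho(0,x)$. ∎

## 3 Main result and methodology

We measure the memory of the initial condition by
$$m(t)=\mathbb E\sup_{\varphi\in\mathcal X}\big(X(t;\varphi)-X^+(t)\big)(0)=\mathbb E\big(\bar X(t)-X^+(t)\big)(0)=u(t)-\nu(F).$$

**Theorem 3.1** (Huse–Fisher law). *For every $\varepsilon\le\varepsilon_0$ there is $C$ such that, for all $t\ge C$, both $\rho(t,0)$ and $m(t)$ lie between*
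$$\exp\big(-\sqrt t\,(\log t)^{C}\big)\qquad\text{and}\qquad\exp\big(-\sqrt t\,(\log t)^{-C}\big).$$

*Proof.* See Section 4 for the upper bounds and Section 7.3 for the lower bounds.

The second theorem concerns local perturbations of arbitrary size and sign. Let
$$\mathcal D_R(t)=\sup_{f\in C_c^\infty(B_R)}\big\|X(t;X^+(0)+f)-X^+(t)\big\|_{L^\infty(B_R)}.$$

**Theorem 3.2** (Lifshitz law). *For every $\varepsilon\le\varepsilon_0$ there is $C$ such that the following hold as $R\to\infty$.*

1. *For every $k$, $\mathbb P(\mathcal D_R(t)>R^{-k})=O(R^{-k})$, uniformly in $t\ge R^2(\log R)^C$.*
2. *$\mathbb P(\mathcal D_R(t)\ge1/10)\to1$, uniformly in $1\le t\le R^2(\log R)^{-C}$.*

*Proof.* See Sections 7.1 and 7.3.

**Remark 3.3.** By Theorem 3.1, $P_t$ has no spectral gap in $L^2(\nu)$, although $\nu$ has a mass gap. The exponential loss of memory of [TW20] therefore cannot hold in the mean in infinite volume.

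**Remark 3.4.** The upper bounds in both theorems do not use item 5 of Proposition 2.1, and they use the smallness of $\varepsilon$ only through item 4. They hold at every temperature at which the plus phase has a mass gap. We do not claim that the powers of the logarithm are optimal. Theorem 3.1 gives convergence to $X^+$ from all initial conditions above $X^+(0)$. We do not treat deterministic initial conditions such as the constant $1$.

For $t\ge1$ we introduce the observable
$$\psi_t=u(t)-P_tF .$$
It is decreasing and takes values in $[0,2u(1)]$. Since $u$ is non-increasing,
$$\nu(\psi_t)=m(t),\qquad\psi_{t+T}\le P_T\psi_t,\qquad\rho(2t,0)\le\|\psi_t\|_2^2\le Cm(t).\tag{3.1}$$

To localise estimates we use a large field outside a ball, which we call a *wall*:
$$W_{R,M}(y)=\ell_M(y)^{18}\,\mathbf 1_{\{|y|\ge R\}},\qquad W_R=W_{R,R}.$$
Inside the wall, a solution which feels it lies above every solution which does not (Corollary 5.3). Near the origin its effect is exponentially small in $R$, by Lemma 2.2(b).

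The key proposition says that a field $h$ can drag a solution at speed $h$, up to logarithms.

**Proposition 3.5.** *There is $C$ with the following property. Let $R\ge C$, $0<h\le1$ and $|x|\le R$, and let $T\ge Rh^{-1}(\log R)^C$ be an integer. Then for every $\varphi\in\mathcal X$ and every decreasing $\psi:\mathcal X\to[0,1]$,*
$$P_T^{W_R}\psi(\varphi)\le P_T^{-h\mathbf 1_{B_{5R}}}\psi^x(\varphi)+e^{-T/C}.$$

*Proof.* See Section 5.2.

By (3.1), the bound $m(t)\le e^{-r}$ trivially gives $\|\psi_t\|_2\le Ce^{-r/2}$. The next proposition almost doubles this exponent, after a time of order $r^2$.

**Proposition 3.6.** *For every $\kappa\in(0,1)$ there is $C$ such that, if $t\ge1$, $r\ge C$ and $m(t)\le e^{-r}$, then*
$$\|\psi_{t+T}\|_2\le e^{-(1-\kappa)r}\qquad\text{for }T\ge r^2(\log r)^C .$$

*Proof.* See Section 6.1.

The last two propositions return from $\|\psi_s\|_2$ to $m$ with a gain, and start the iteration.

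**Proposition 3.7.** *Let $\theta=1/30$. Suppose that $r$ is large enough, $\sqrt r\le r'\le r$, $t,s\ge1$ and $m(t)\le e^{-r'}$. Then*
$$m(t+1+s)\le e^{-\theta r'}\|\psi_s\|_2+e^{-2r}.$$

*Proof.* See Section 6.2.

**Proposition 3.8.** *We have $m(t)\to0$ as $t\to\infty$.*

*Proof.* See Section 6.3.

## 4 Proof of the main theorem

Here we prove the upper bounds in Theorem 3.1. Set $\lambda=\theta/2$ and $a=\theta\lambda/2=\lambda^2$. Let $C_1$ be the constant of Proposition 3.6 for $\kappa=a/2$. We show that there are $r_0,A$ such that
$$m(\mathcal T(r))\le e^{-r}\quad\text{for all }r\ge r_0,\qquad\text{where }\mathcal T(r)=Ar^2(\log r)^{C_1}.\tag{4.1}$$

Choose $r_0$ large. By Proposition 3.8 we can then choose $A\ge2/\lambda^2$ so large that (4.1) holds on $[r_0,(1+a)r_0/\lambda]$.

Suppose that (4.1) holds on $[r_0,r_1]$, and let $r_0/\lambda\le r\le r_1$. With $s=\mathcal T(r)+r^2(\log r)^{C_1}$, Proposition 3.6 gives $\|\psi_s\|_2\le e^{-(1-a/2)r}$. Proposition 3.7 with $r'=\lambda r$ then gives
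$$m(\mathcal T(\lambda r)+1+s)\le e^{-2ar-(1-a/2)r}+e^{-2r}\le e^{-(1+a)r}.$$
The time on the left satisfies
$$\mathcal T(\lambda r)+1+s\le(1+2\lambda^2)\,\mathcal T(r)\le(1+a)^2\,\mathcal T(r)\le\mathcal T((1+a)r).$$
Since $m$ is non-increasing, (4.1) holds on $[r_0,(1+a)r_1]$. By induction it holds for all $r\ge r_0$. This is the upper bound on $m$, and the one on $\rho$ follows from (3.1). ∎

## 5 Pathwise estimates on the difference of two solutions

### 5.1 Local estimates

**Lemma 5.1.** *There are universal constants $C_0,C$ with the following property. Let $v$ solve (2.2) in $Q_{1/2}(z)$, where $\sum_j\|A_j\|_{\mathcal C^{-\alpha}}\le K$ for some $K\ge1$. Let $\lambda\ge C_0K^2$ and $|g|\le2\lambda^3$. Then $|v|\le C\lambda$ and $\|v\|_{\mathcal C^{1/2}}\le C\lambda^2$ on $Q_{1/4}(z)$. If in addition $g\ge\lambda^3$, then $v(z)\ge\lambda/2$.*

*Proof.* Suppose first that $v$, $g$ and the norms of the $A_j$ are bounded on a cylinder. Then $v$ is bounded in $\mathcal C^{3/2}$, and is Hölder continuous in time, on any smaller cylinder. This is the interior Schauder estimate: the right-hand side of (2.2) is bounded in $\mathcal C^{-\alpha}$ by $C(1+\|v\|_{\mathcal C^{1/2}})$, and the last norm is absorbed by interpolation between $L^\infty$ and $\mathcal C^{3/2}$.

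Next, the rescaled function $\lambda^{-1}v(t_0+\lambda^{-2}t,y_0+\lambda^{-1}y)$ solves an equation of the form (2.2). The field is multiplied by $\lambda^{-3}$, and the local norms of the $A_j$ by at most $C\lambda^{\alpha-1}$.

We claim that a solution in $Q_2$ with $\sum\|A_j\|\le1$ and $|g|\le2$ is bounded on $Q_1$ by a universal constant. We use the doubling argument of [PQS07]. Suppose that $\sup_{Q_1}|v_n|\to\infty$. Let $d(z)$ be the largest $r$ with $Q_r(z)\subset Q_{3/2}$, let $z_n$ maximise $d|v_n|$, and put $M_n=|v_n(z_n)|$. Then $M_nd(z_n)\to\infty$, and $|v_n|\le2M_n$ on $Q_{d(z_n)/2}(z_n)$.

Rescale around $z_n$ by $M_n$. By the Schauder estimate, a subsequence converges to a bounded solution of $(\partial_t-\Delta)v=-v^3$ on $(-\infty,0]\times\mathbb R^2$ with $|v(0,0)|=1$. Comparison with the ODE shows that every such solution vanishes. This contradiction proves the claim.

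The two upper bounds follow by rescaling by $\lambda$ around each point of $Q_{1/4}(z)$.

If the last assertion failed for arbitrarily large $C_0$, rescaling around $z$ would give in the limit a bounded function on $(-\infty,0]\times\mathbb R^2$ with $(\partial_t-\Delta)v\ge1-v^3$ and $v(0,0)\le\frac12$. But comparison with the ODE gives $v\ge1$. ∎

Let $X=Z_s+v$ and $X'=Z_s+v'$ be solutions with fields $g$ and $g'$. Then $D=X-X'$ solves
$$(\partial_t-\Delta)D=VD+k,\tag{5.1}$$
with $k=g-g'$ and
$$V=-(v^2+vv'+v'^2)+A_2(v+v')+A_1.\tag{5.2}$$

**Lemma 5.2.** *Let $D$ be continuous and locally bounded in $\mathcal C^{1/2}$. Suppose that it solves (5.1) with $k\ge0$ locally bounded.*

1. *Let the domain be $[s,t]\times\Omega$, where $\Omega$ is a ball, the exterior of a ball, or $\mathbb R^2$. Suppose that $D$ and the local $\mathcal C^{-\alpha}$ norms of $V$ are bounded by a power of $\log(2+|y|)$. If $D\ge0$ on the parabolic boundary, then $D\ge0$.*
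2. *If $D\ge0$, $k\ge h\ge0$ and $\|V\|_{\mathcal C^{-\alpha}}\le\Lambda$ on $Q_{1/4}(z)$, with $\Lambda\ge1$, then $D(z)\ge ch\Lambda^{-4}$.*

*Proof.* We use an exponential transform, as in [HL15]. Let $w$ solve $(\partial_t-\Delta)w=V$ with zero initial condition, after cutting off $V$ outside the domain if necessary. Then $w$ and $\nabla w$ are continuous functions, and $\tilde D=e^{-w}D$ solves
$$(\partial_t-\Delta-2\nabla w\cdot\nabla)\tilde D=|\nabla w|^2\tilde D+e^{-w}k .$$
In case 1, $w$ and $\nabla w$ grow at most like a power of $\log(2+|y|)$. The classical maximum principle, in its Phragmén–Lindelöf form, therefore applies.

In case 2 we first rescale space by $4\Lambda^2$ and time by $16\Lambda^4$ around $z$. Then $|w|+|\nabla w|\le C$ on $Q_1(0)$, and the source is at least $h\Lambda^{-4}/16$. For small $c$, the function $ch\Lambda^{-4}(1+t-|y|^2)$ is a subsolution, and it is non-positive on the parabolic boundary. ∎

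**Corollary 5.3.** *Let $M$ be large and assume that $\mathcal G_s(M)$ holds. Let $t\in[s+\frac12,s+1]$, $y\in\mathbb R^2$ and $\ell=\ell_M(y)$. Let $X,X'$ be solutions in $Q_{1/2}(t,y)$ whose fields satisfy $|g|,|g'|\le2\ell^{18}$ there.*

(a) *The norms $\|X-X'\|_{\mathcal C^{1/2}}$ and $\|V\|_{\mathcal C^{-\alpha}}$ on $Q_{1/4}(t,y)$ are at most $\ell^C$.*

(b) *If $|g\mp\ell_M^{18}|\le1$ and $|g'|\le1$ in the cylinder, then $\pm(X-X')(t,y)\ge1$.*

(c) *If $X\ge X'$ and $g-g'\ge h\ge0$ in the cylinder, then $(X-X')(t,y)\ge h\ell^{-C}$.*

*Proof.* We apply Lemma 5.1 with $K=\ell^2$. The choice $\lambda=\ell^6$ gives (a), and then Lemma 5.2 gives (c). For (b), the choices $\lambda^3=\frac34\ell^{18}$ and $\lambda=C_0\ell^4$ give
$$\pm v(t,y)\ge\ell^6/3,\qquad|v'(t,y)|\le C\ell^4.\tag{5.3}$$
This proves (b). ∎

We also use an elementary interpolation bound. If $D\ge0$ and $\|D\|_{\mathcal C^{1/2}(B(y,1/4))}\le\Lambda$, then
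$$D(y)\le C\Lambda^{4/5}\Big(\int_{B(y,1/4)}D\Big)^{1/5}.\tag{5.4}$$

### 5.2 Proof of Proposition 3.5

Let $X$ be the solution with field $W_R$, noise $\xi$ and initial condition $\varphi$. We will construct an adapted Lipschitz path $b(t)$. It starts at $0$, moves along the segment towards $x$ with speed either $0$ or $\beta=h(\log R)^{-C_2}$, and stays at $x$ once it arrives. The constant $C_2$ is fixed in Step 3.

Put $\xi'(t,\cdot)=\tau_{b(t)}\xi(t,\cdot)$. Translations are unitary and $b$ is adapted, so $\xi'$ is a space-time white noise by Lévy's characterisation. Let $X'$ be the solution with field $-h\mathbf 1_{B_{5R}}$, noise $\xi'$ and initial condition $\varphi$. Let $Y(t)=\tau_{b(t)}X(t)$. We will show that
$$X'(n)\le Y(n)\ \text{ for all integers }n\ge0,\qquad\mathbb P(b(T)\ne x)\le e^{-cT}.\tag{5.5}$$
This proves the proposition, because on $\{b(T)=x\}$ we then have $\psi^x(X'(T))\ge\psi^x(\tau_xX(T))=\psi(X(T))$.

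*Step 1 (Construction of $b$).* Suppose that $b$ is defined up to time $n$ and that $X'(n)\le Y(n)$. We keep $b$ constant on $[n,n+\frac34]$, and tentatively let it move with speed $\beta$ on $[n+\frac34,n+1]$.

Let $Z,A_j$ and $Z',A_j'$ be the objects started at time $n$ from $\xi$ and from the tentative $\xi'$. Let $\sigma$ be the first time $t\ge n+\frac14$ at which
$$\sum_j\|A_j(t)\|_{\mathcal C^{-\alpha}(B(y,1))}\vee\sum_j\|A'_j(t)\|_{\mathcal C^{-\alpha}(B(y,1))}>\ell_R(y)^2\quad\text{for some }y,$$
or at which $b(t)=x$. We set $\sigma=n+1$ if there is no such time. We freeze $b$ on $[\sigma,n+1]$.

Given the past at time $n$, the tentative path is deterministic, and the increments of both noises are white. By (2.4), with conditional probability at least $\frac12$ the path therefore advances by $\beta/4$ or reaches $x$. For $T\ge20R/\beta$, the binomial tail bound gives the second assertion of (5.5).

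While $b$ is constant, $Y$ solves (2.1) with noise $\xi'$ and field $\tau_bW_R\ge0$. So the order $X'\le Y$ is preserved during such times. It remains to show that $D=Y-X'\ge0$ on $[n+\frac34,\sigma]$ when $\sigma>n+\frac34$. In this case the bounds on $A_j$ and $A_j'$ hold throughout $[n+\frac14,\sigma]$.

*Step 2 (The far region).* The function $\zeta=\tau_bZ-Z'$ vanishes up to time $n+\frac34$ and solves
$$(\partial_t-\Delta+1)\zeta=-\dot b\cdot\nabla\tau_bZ .$$
The right-hand side is locally in $\mathcal C^{-1-\alpha}$. Since $|b|\le R$, the weights $\ell_R(y-b)$ and $\ell_R(y)$ differ at most by a factor $2$. The Schauder estimate thus gives $\|\zeta\|_{\mathcal C^{1/2}(B(y,1))}\le C\ell_R(y)^2$.

Write $X=Z+v$ and $X'=Z'+v'$, so that $D=\tau_bv+\zeta-v'$. Let $|y|\ge3R$ and $t\in[n+\frac12,\sigma]$. Then $y-b$ lies inside the wall. We apply (5.3) to $v$ at $y-b$ and to $v'$ at $y$; this uses the noise only up to time $t$. We obtain
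$$D(t,y)\ge c\ell_R(y)^6-C\ell_R(y)^4\ge1 .\tag{5.6}$$

*Step 3 (The near region).* Translations commute with spatial mollification. Hence the Wick powers of $\tau_bZ=Z'+\zeta$ are given by the binomial formula. It follows that $\tau_bv+\zeta$ solves (2.2) with coefficients $A'_j$ and with $g$ replaced by $\tau_bW_R-\dot b\cdot\nabla Y$. So in $B_{5R}$,
$$(\partial_t-\Delta)D=VD+k-\dot b\cdot\nabla Y,\qquad k=\tau_bW_R+h\ge h,$$
where $V$ is given by (5.2) for the pair $\tau_bv+\zeta$ and $v'$. By Lemma 5.1, the local $\mathcal C^{-\alpha}$ norms of $V$ and $Y$ on $[n+\frac12,\sigma]\times B_{5R}$ are at most $\Lambda=(\log R)^C$.

We remove the last term by a corrector. Let $\varsigma$ be a smooth cut-off supported in $B_{5R}$ and equal to one on $B_{4R}$. Let $\omega$ solve
$$(\partial_t-\Delta+\lambda)\omega=\varsigma V\omega-\varsigma\,\dot b\cdot\nabla Y,\qquad\omega(n+\tfrac12)=0 .$$
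The operator $(\partial_t-\Delta+\lambda)^{-1}$ maps $L^\infty\mathcal C^{-\alpha}$ to $L^\infty\mathcal C^{1/2}$ with norm at most $C\lambda^{-1/2}$. It maps $L^\infty\mathcal C^{-1-\alpha}$ to $L^\infty\mathcal C^{1/2}$ with norm at most $C$. For $\lambda$ a large multiple of $\Lambda^2$, a contraction argument therefore gives $\|\omega\|_{\mathcal C^{1/2}}\le C\beta\Lambda$.

We now choose $C_2$ so that $\beta\le h\Lambda^{-6}$. In $B_{4R}$ the function $E=D-\omega$ solves
$$(\partial_t-\Delta)E=VE+k+\lambda\omega,\qquad k+\lambda\omega\ge h-Ch\Lambda^{-3}\ge h/2 .$$
It is non-negative at time $n+\frac12$, and by (5.6) it is non-negative on $\{|y|=4R\}$. By the first part of Lemma 5.2, $E\ge0$. By the second part, $E\ge ch\Lambda^{-4}$ on $[n+\frac34,\sigma]\times B_{3R}$.

Since $|\omega|\le Ch\Lambda^{-5}$, we get $D\ge0$ on this set. Together with (5.6), this proves (5.5). ∎

## 6 Coupling estimates

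### 6.1 Proof of Proposition 3.6

Let $R=10r/\gamma$ and $|x|=R$. Let $h=\delta/R$, where $\delta$ depends on $\kappa$ and is fixed below, and put $g=-h\mathbf 1_{B_{5R}}$. By (3.1), $\|\psi_t\|_2$ is non-increasing in $t$. It therefore suffices to bound $\|P_T\psi_t\|_2$ for $T=\lceil Rh^{-1}(\log R)^C\rceil$, with $C$ as in Proposition 3.5.

Set $\Psi=P_T^{W_R}\psi_t$. The function $P_T\psi_t-\Psi=P_T^{W_R}P_tF-P_{T+t}F$ is non-negative and bounded. By Lemma 2.2(b) its mean is at most $Ce^{-\gamma R/2}$. Hence
$$\|P_T\psi_t-\Psi\|_2^2\le Ce^{-5r}.\tag{6.1}$$

By comparison, $\Psi\le P_T^g\psi_t$. By Proposition 3.5, $\Psi\le P_T^g\psi_t^x+Ce^{-cT}$. We multiply these two bounds and use (2.3). With $\Phi=\psi_t\psi_t^x$ this gives
$$\Psi^2\le P_T^g\Phi+Ce^{-cT}.$$
The function $P_T^g\Phi$ is decreasing, $\nu_g\preceq\nu$, and $\nu_g$ is invariant for $P^g$. Therefore $\nu(P_T^g\Phi)\le\nu_g(\Phi)$. Hölder's inequality with exponent $2/\kappa$ and Lemma 2.2(a) give
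$$\nu_g(\Phi)\le Ce^{C_\kappa\delta R}\,\nu(\Phi)^{1-\kappa/2}.$$
Finally, by Lemma 2.2(c),
$$\nu(\Phi)=m(t)^2+\rho(2t,x)\le Ce^{-2r}.$$
We choose $\delta$ so that $C_\kappa\delta R\le\kappa r/2$. Then $\|\Psi\|_2\le Ce^{-(1-3\kappa/4)r}$, and the claim follows from (6.1). ∎

### 6.2 Proof of Proposition 3.7

Let $R=10r/\gamma$, $M=e^r$ and $\eta=e^{-r'/20}$. Let $X^1$ and $X^2$ start from $X^+(t)$ at time $t$, with fields $W_{R,M}$ and $W_{R,M}+\eta\mathbf 1_{B_{R+3}}$ respectively. Then $X^+\le X^1\le X^2$. From now on all solutions are evaluated at time $t+1$.

Let $\mathcal E$ be the intersection of $\mathcal G_t(M)$ with the event
$$\int_{B_{R+2}}(\bar X-X^+)\le e^{-r'/2}.$$
By (2.4) and Markov's inequality, $\mathbb P(\mathcal E^c)\le e^{-r'/3}$.

We claim that $\bar X\le X^2$ on $\mathcal E$. For $|y|\ge R+1$ this is Corollary 5.3(b). For $|y|\le R+1$, part (a) together with (5.4), and part (c), give
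$$\bar X-X^+\le r^Ce^{-r'/10}\le\eta r^{-C}\le X^2-X^+ .$$

On $\mathcal E$ we thus have $\psi_s(\bar X)\ge\psi_s(X^2)$. On $\mathcal E^c$ we have $\psi_s(\bar X)\ge0\ge\psi_s(X^2)-\psi_s(X^+)$. By the Markov property,
$$\begin{aligned}m(t+1+s)&=\mathbb E[\psi_s(X^+)-\psi_s(\bar X)]\\&\le\mathbb E[\psi_s(X^+)-\psi_s(X^1)]+\mathbb E[\psi_s(X^1)-\psi_s(X^2)]+\mathbb E[\psi_s(X^+)\mathbf 1_{\mathcal E^c}].\end{aligned}$$
By Lemma 2.2(b), the first term is at most $Cr^{18}e^{-\gamma R/2}\le e^{-2r}$. The third is at most $e^{-r'/6}\|\psi_s\|_2$.

For the second term, note that $X^2$ is obtained from $X^1$ by a Cameron–Martin shift of norm at most $C\eta R\le1$. Its density $\mathcal R$ satisfies $\mathbb E(\mathcal R-1)^2\le C\eta^2R^2$. Since $0\le\psi_s(X^1)\le\psi_s(X^+)$, the second term equals
$$\mathbb E[\psi_s(X^1)(1-\mathcal R)]\le C\eta R\,\|\psi_s\|_2 .$$
Adding the three bounds completes the proof. ∎

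### 6.3 Proof of Proposition 3.8

Fix a large $R$. Let $X'$ be a solution with field $W_R$, initial law $\nu$, and a white noise $\xi'$ which we now couple with $\xi$. Put $k=\ell_R^{18}\mathbf 1_{B_R}$.

On a time interval $[n,n+1]$, the laws of $\xi$ and $\xi+k/\sqrt{2\varepsilon}$ are equivalent. So there is a coupling of two white noises on this interval under which
$$\xi'=\xi+k/\sqrt{2\varepsilon}\quad\text{and}\quad\mathcal G_n(R)\text{ holds for }\xi$$
with a probability $p_R>0$. We use independent copies of this coupling on successive intervals until this event occurs, and take $\xi'=\xi$ afterwards.

On the successful interval, $X'$ solves (2.1) with noise $\xi$ and field $\ell_R^{18}$ on the whole plane. Corollary 5.3(b) then gives $X'(n+1)\ge\bar X(n+1)$, and this order persists. Hence $X'(t)\ge\bar X(t)$ with probability tending to one.

By Lemma 5.1, $F(X'(t))$ and $F(\bar X(t))$ have bounded second moments for $t\ge1$. Using Lemma 2.2(b) we conclude that
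$$\limsup_{t\to\infty}m(t)\le\limsup_{t\to\infty}\mathbb EF(X'(t))-\nu(F)\le Ce^{-\gamma R/2}.$$
Now let $R\to\infty$. ∎

## 7 Applications to the Lifshitz law

Since $m(t)\to0$, we have $\bar X_s\downarrow X^+$ as $s\to-\infty$. So $X^+$ is a function of the past noise, and it dominates every solution on $\mathbb R\times\mathbb R^2$ with field $g\le0$. By symmetry there is a minimal stationary solution $X^-$, with law $\nu^-$, and all our results have a *flipped* version. For $g\le0$ with compact support, $X^g$ denotes a stationary solution with field $g$, noise $\xi$ and law $\nu_g$. It satisfies $X^g\le X^+$.

We call an event *overwhelming* if its complement has probability $O(R^{-k})$ for every $k$. We call a non-negative random function *negligible* if, for every $k$, it is at most $R^{-k}$ on $B_{2R}$ on an overwhelming event.

By (5.4), Corollary 5.3(a) and Markov's inequality, a non-negative difference $D$ of two solutions, at least one time unit after they start, is negligible if $\sup_z\mathbb EF^z(D)=O(R^{-k})$ for every $k$. In particular $\bar X(t)-X^+(t)$ is negligible for $t\ge R$, by the upper bound in Theorem 3.1.

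### 7.1 Proof of the first part of Theorem 3.2

Write $X_f=X(\cdot\,;X^+(0)+f)$, and let $X^\downarrow$ be the infimum of $X_f$ over $f\in C_c^\infty(B_R)$. It is a decreasing limit of solutions, and hence a solution on $(0,\infty)$. Since $X_f\le\bar X$, it suffices to show that $X^+(t)-X^\downarrow(t)$ is negligible.

Suppose that we have a field $g\le0$ and a time $t_0>0$ such that
$$\log\|d\nu_g/d\nu\|_2\le\mathsf B\qquad\text{and}\qquad\{X^g(t_0)\le X^\downarrow(t_0)\}\text{ is overwhelming}.\tag{7.1}$$
For $s\ge1$, the function $P_sF^z$ is bounded and increasing. Together with (3.1) this gives
$$\mathbb EF^z\big(X^+-X^\downarrow\big)(t_0+s)\le\nu(F)-\nu_g(P_sF^z)+O(R^{-k})\le Ce^{\mathsf B}m(s)^{1/2}+O(R^{-k}).$$
If $\mathsf B\ge R$, the upper bound in Theorem 3.1 shows that $X^+(t)-X^\downarrow(t)$ is negligible for $t\ge t_0+\mathsf B^2(\log\mathsf B)^C$.

We use this twice: first with $\mathsf B$ of the order of the area of $B_R$, and then with $\mathsf B$ of the order of its perimeter. Let
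$$\mathcal A=\{R+2\le|y|\le R+4\}.$$
If we extend $X_f$ by $X^+$ to negative times, it is a solution near $\mathcal A$ at all times.

*Step 1 (A polynomial bound).* Take $g=-\ell_R^{18}\mathbf 1_{B_{R+5}}$ and assume $\mathcal G_{-1/2}(R)\cap\mathcal G_0(R)$. By Corollary 5.3(b), $X^g\le X_f$ on $[0,1]\times\mathcal A$ and on $\{1\}\times B_{R+4}$.

Outside $B_R$ we have $X^g(0)\le X^+(0)=X_f(0)$. Lemma 5.2 in the exterior of $B_{R+3}$ therefore gives $X^g(1)\le X_f(1)$ on the whole plane, for all $f$. By Lemma 2.2(a), (7.1) holds with $t_0=1$ and $\mathsf B=R^2(\log R)^C$. Hence $X^+(t)-X^\downarrow(t)$ is negligible for $t\ge R^5$.

*Step 2 (The sharp bound).* Now take
$$g=-\ell_R^{18}\,\mathbf 1_{\{R+1\le|y|\le R+5\}}-R^{-1}\mathbf 1_{B_{R+5}}.\tag{7.2}$$
By Lemma 2.2(a) we can take $\mathsf B=\mathsf B(R)=R(\log R)^C$.

We work on the overwhelming event that $\mathcal G_s(R)$ holds for all $s\in\frac12\mathbb Z$ with $|s|\le2R^6$. On $[-R^6,R]\times\mathcal A$, Corollary 5.3(b) shows that $X^g$ lies below every solution with zero field. As in Step 1, it follows that $X^g(R)\le X_f(R)$ outside $B_{R+2}$, for all $f$.

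To treat the inside, choose $f'\ge0$ in $C_c^\infty(B_{R+5})$ so large that $X^-+f'\ge X^g$ on $B_{R+4}$ at time $-R^6$. Let $\hat X$ be the solution started from $X^-+f'$ at that time.

On $\mathcal A$ we have $\hat X\ge X^-\ge X^g$. By Lemma 5.2, $\hat X\ge X^g$ on $[-R^6,R]\times B_{R+3}$. Corollary 5.3(c) improves this to
$$X^g(R)\le\hat X(R)-R^{-1}(\log R)^{-C}\quad\text{on }B_{R+2}.$$

The flipped version of Step 1, with radius $R+5$, shows that $\hat X(R)-X^-(R)$ is negligible. Since Step 1 is uniform in the perturbation, it does not matter that $f'$ is random. Let $\underline X$ be the minimal solution started at time $0$. By the flipped upper bound in Theorem 3.1, $X^-(R)-\underline X(R)$ is negligible as well. So on an overwhelming event,
$$X^g(R)\le\underline X(R)\le\min\{X^\downarrow(R),X^-(R)\}\quad\text{on }B_{R+2}.\tag{7.3}$$
Thus (7.1) holds with $t_0=R$ and $\mathsf B=\mathsf B(R)$, which completes the proof. ∎

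### 7.2 A slow observable

Let $d=\lceil(\log R)^2\rceil$. Let $\Sigma\subset\mathbb Z^2\cap B_{R/2}$ be a square of side comparable to $R$ which is partitioned into $n\ge cR^2/d^2$ boxes of side $d$. For a box $\Lambda$, let
$$a_\Lambda(\varphi)=\max_\pi\min_{z\in\pi}F^z(\varphi),$$
where $\pi$ runs over the nearest-neighbour paths in $\Lambda$ joining its left and right sides.

As a function of the variables $F^z$, this is increasing and $1$-Lipschitz for the supremum norm. Let $\tilde a_\Lambda$ be a smooth mollification of it, with the same two properties and with $|\tilde a_\Lambda-a_\Lambda|\le\frac1{10}$. Let $\vartheta$ be smooth and decreasing, equal to $1$ on $(-\infty,-\frac14]$ and to $0$ on $[\frac14,\infty)$. The decreasing observable
$$N=\sum_\Lambda\vartheta(\tilde a_\Lambda)$$
counts the boxes in the minus phase.

**Lemma 7.1.** *Let $g$ be given by (7.2) and let $\mathsf B=\mathsf B(R)$. As $R\to\infty$ the following hold.*

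1. *$\nu(N=0,\ \tilde a_\Lambda\ge\frac25\text{ for all }\Lambda)\to1$ and $\nu_g(N=n)\to1$.*
2. *For $t\le R^2(\log R)^{-C}$, we have $\mathbb P\big(|N(X^+(t))-N(X^+(0))|\ge n/4\big)\le e^{-10\mathsf B}$.*

We will use Newman's inequality [Ne80]. If the random variables $Y_i$ are positively associated, and $f,f'$ are functions of two subfamilies $I,J$ with partial derivatives bounded by $L$, then
$$|\operatorname{Cov}(f,f')|\le CL^2\sum_{i\in I,\,j\in J}\operatorname{Cov}(Y_i,Y_j).\tag{7.4}$$
The variables $F^z(X^+(t))$ are positively associated, by the FKG inequality and (2.3).

*Proof of Lemma 7.1.* A *bad path* is a self-avoiding path of $d-1$ bad blocks, with diagonal steps allowed. Call a box *mixed* if it contains a bad path, and let $H$ be the number of mixed boxes. There are at most $d^28^d$ possible paths in a box. By item 5 of Proposition 2.1, any $j$ given boxes are all mixed with probability at most $e^{-dj}$. Hence
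$$\nu(e^H)\le(1+2e^{-d})^n\le2.\tag{7.5}$$

By planar duality, a box which is not mixed is crossed in both directions by nearest-neighbour paths of good blocks. Neighbouring good blocks share sites, so these crossings have a common sign. If the sign is $+$, then $a_\Lambda\ge\frac12$. If it is $-$, the vertical crossing meets every path $\pi$, and $a_\Lambda\le-\frac12$. So only mixed boxes contribute to the gradient of $N$ in $L^2(\mathbb R^2)$, and
$$\|\nabla N\|_{L^2}^2\le CH.\tag{7.6}$$

*Part 1.* With $\nu$-probability tending to one, $\Sigma$ contains no bad path. Then every union of two adjacent boxes is crossed lengthwise by good blocks, and so all boxes have the same sign. Call the two resulting events $\mathcal P_+$ and $\mathcal P_-$.

Since $\nu^-\preceq\nu$ and $N$ is decreasing, $\nu(\mathcal P_-)\le\nu(\mathcal P_+)+o(1)$. For two boxes at a distance of order $R$, the covariance of the variables $\vartheta(\tilde a_\Lambda)$ is $\nu(\mathcal P_+)\nu(\mathcal P_-)+o(1)$. It tends to zero by (7.4) and item 4 of Proposition 2.1. Hence $\nu(\mathcal P_+)\to1$, which is the first claim.

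By symmetry $\nu^-(N=n)\to1$. The second claim now follows from (7.3), since $N$ is decreasing.

*Part 2.* Apply Itô's formula to $X^+$ and to its time reversal, which has the same law, as in [LZ88]. This gives
$$N(X^+(t))-N(X^+(0))=\tfrac12(M_t-\hat M_t).$$
Here $M$ is a continuous martingale and $\hat M_t$ has the same law as $M_t$. By (7.6), $\langle M\rangle_t\le C\int_0^tH(X^+(s))\,ds$.

By Jensen's inequality and (7.5), the last integral exceeds $11\mathsf Bt$ with probability at most $2e^{-11\mathsf B}$. The exponential martingale inequality then bounds the probability in the statement by
$$4e^{-11\mathsf B}+4\exp\big(-cn^2/(\mathsf Bt)\big).$$
This is at most $e^{-10\mathsf B}$ if $t\le c'n^2/\mathsf B^2$ with $c'$ small. ∎

### 7.3 The lower bounds

*Proof of the lower bounds in Theorem 3.1.* Let $t\le R^2(\log R)^{-C}$. Let $\Theta$ be smooth and increasing, equal to $0$ on $(-\infty,0]$ and to $1$ on $[\frac14,\infty)$. Put
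$$f=\Theta(N/n-\tfrac12),\qquad f'=\Theta(N/n).$$
By Lemma 7.1, $\nu(f')\to0$ and $\nu_g(f)\to1$. The Cauchy–Schwarz inequality then gives $\nu(f)\ge\frac14e^{-2\mathsf B}$.

If $f(X^+(0))>0$ and $N$ changes by less than $n/4$, then $f'(X^+(t))=1$. Therefore
$$\operatorname{Cov}\big(f(X^+(0)),f'(X^+(t))\big)\ge\nu(f)\big(1-\nu(f')\big)-e^{-10\mathsf B}\ge e^{-3\mathsf B}.$$
By (7.4) and Lemma 2.2(c), the left-hand side is at most $CR^4\rho(t,0)$. So $\rho(t,0)\ge e^{-4\mathsf B(R)}$.

Given a large $t$, we choose $R=\sqrt t\,(\log t)^{C'}$ with $C'$ large. This gives the lower bound on $\rho$, and the one on $m$ follows from (3.1). ∎

*Proof of the second part of Theorem 3.2.* Choose $R_1=R(\log R)^{-C}$ so that $\mathsf B=\mathsf B(R_1)\le\gamma R/20$. Let $g$, $N$ and $n$ be the objects above for the radius $R_1$. Let $X^1$ and $X^2$ start from $X^g(-1)$ at time $-1$, with fields $0$ and $W_{R/2}$ respectively.

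For $|z|\le R_1$ and $t\ge1$, the function $P_t^{W_{R/2}}F^z-P_tF^z$ is bounded and non-negative. By Lemma 2.2(b) its $\nu$-mean is at most $Ce^{-\gamma R/4}$. The Cauchy–Schwarz inequality gives
$$\mathbb EF^z(X^2(t)-X^1(t))\le Ce^{\mathsf B}e^{-\gamma R/8}\le e^{-cR}.\tag{7.7}$$

Choose $f\le0$ in $C_c^\infty(B_R)$ such that $X^+(0)+f\le X^2(0)$ on $B_{R-1}$. Assume $\mathcal G_{-1/2}(R/2)\cap\mathcal G_0(R/2)$. Corollary 5.3(b) gives $X_f\le X^+\le X^2$ on $[0,1]\times\{|y|\ge R-2\}$. Lemma 5.2 extends the bound $X_f\le X^2$ to $[0,1]\times B_{R-2}$. By comparison, $X_f(t)\le X^2(t)$ for all $t\ge1$.

Now let $1\le t\le R_1^2(\log R_1)^{-C}$. The law of the path $X^1$ has a density of $L^2$ norm at most $e^{\mathsf B}$ with respect to the law of $X^+$. By Lemma 7.1, with probability tending to one we therefore have $N(X^1(t))\ge n/2$, while $\tilde a_\Lambda(X^+(t))\ge\frac25$ for all boxes.

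Some box then has $\tilde a_\Lambda(X^1(t))<\frac14$. Since $\tilde a_\Lambda$ is increasing and $1$-Lipschitz, some site $z$ of this box satisfies $F^z(X^+(t)-X^1(t))\ge\frac3{20}$. By (7.7) and $X_f\le X^2$, with probability tending to one we obtain $F^z(X^+(t)-X_f(t))\ge\frac1{10}$. Hence $\mathcal D_R(t)\ge\frac1{10}$. ∎

## Appendix A

We prove item 5 of Proposition 2.1. The constants here do not depend on $\varepsilon$, $L$ or $h$.

Let $L$ be a multiple of $4$, and let $Z$ be the Gaussian field on the torus with covariance $\varepsilon(1-\Delta)^{-1}$. With respect to the law of $Z$, the measure $\mu_{L,h}$ has a density proportional to $e^{-U/\varepsilon}$, where
$$U(\varphi)=\int\Big(\tfrac14{:}\varphi^4{:}-{:}\varphi^2{:}+\tfrac14-h\varphi\Big).$$
For $w\in H^1$ let $S(w)=\int\big(\frac12|\nabla w|^2+\frac14(w^2-1)^2\big)$.

Fix one of the four tilings of the torus by blocks, and let $G(\varphi)$ be the number of its good blocks. By the Poincaré inequality there is $c_0>0$ with the following property. If a block contributes less than $c_0$ to $S(w)$, then the four averages $F^z(w)$ in it are within $\frac14$ of the same minimiser $\pm1$. Thus every block in which all $|F^z(Z)|\le\frac14$ contributes at least $c_0$ to $S(w)+c_0G(Z+w)$.

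The Boué–Dupuis formula, as used in [BG20], gives
$$-\varepsilon\log\mathbb Ee^{-(U+c_0G)(Z)/\varepsilon}\ge\mathbb E\inf_{w\in H^1}\Big[U(Z+w)+c_0G(Z+w)+\tfrac12\|w\|_{H^1}^2\Big].$$
Expand the Wick powers of $Z+w$. On each unit square, use the duality between $\mathcal C^{-\alpha}$ and $B^\alpha_{1,1}$, interpolation between $L^1$ and $W^{1,1}$, and Young's inequality. For every $\delta>0$ and $h\le\delta$ this gives
$$U(Z+w)+\tfrac12\|w\|_{H^1}^2\ge S(w)-C\delta\,\big(S(w)+L^2\big)-C_\delta\sum_zK_z^p .$$
Here $p$ is a fixed exponent, and $K_z$ is the sum of the $\mathcal C^{-\alpha}$ norms near $z$ of the first four Wick powers of $Z$. All moments of $K_z$ tend to zero with $\varepsilon$, uniformly in $L$.

Choosing first $\delta$ and then $\varepsilon$ small, we find that the expected infimum is at least $2c_1L^2$ for some $c_1>0$. On the other hand, the shift $Z\mapsto Z+1$ and Jensen's inequality give $\varepsilon\log\mathbb Ee^{-U(Z)/\varepsilon}\ge-c_1L^2$ for small $\varepsilon$. Hence
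$$\mu_{L,h}(G=0)\le e^{-c_1L^2/\varepsilon}.$$

The event that a block is bad is invariant under the reflections of the block. By the chessboard estimate [FS77], any $j$ blocks of the tiling are all bad with probability at most $e^{-4c_1j/\varepsilon}$. An arbitrary set of $j$ blocks contains at least $j/4$ blocks from one tiling, so they are all bad with probability at most $e^{-c_1j/\varepsilon}$. This event is open, so the bound passes to the limit $\nu$. It remains to take $\varepsilon\le c_1/10$. ∎
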